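\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Coro}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\fk}{\mathfrak k}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
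\newcommand{\ra}{\rangle}

\begin{document}

\title{Ergodicity near analytic elliptic equilibria\\ and isolated quasi-periodic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In any number $d\geq2$ of degrees of freedom, we construct real analytic Hamiltonians that are arbitrarily close, on a prescribed complex domain, to a linear function of the actions, and we determine their compactly supported invariant measures. For a residual set of frequencies we obtain:
\begin{itemize}
\item[$i)$] Weakly coupled oscillators that are ergodic on every energy level near the equilibrium. Each level carries $d$ periodic orbits and no other minimal set.
\item[$ii)$] Lagrangian quasi-periodic tori that are completely isolated. This answers a question of Farr\'e and Fayad, who asked it also for smooth Hamiltonians.
\item[$iii)$] Elliptic equilibria with linear Birkhoff normal form from which almost every orbit escapes.
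\item[$iv)$] Ergodic real analytic Hamiltonian pseudo-rotations on $\C P^n$ and on every closed toric symplectic manifold.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $d\geq 2$, let $\om\in\R^d$ have rationally independent coordinates, and let $H$ be a real analytic Hamiltonian of one of the two forms
\begin{align}
H(\theta,r)&=\la\om,r\ra+\cO(r^2), &&(\theta,r)\in\T^d\times\R^d, \tag{T}\label{T}\\
H(x,y)&=\la\om,I\ra+\cO(|(x,y)|^3), &&(x,y)\in\R^{2d},\quad I_j=\tfrac12(x_j^2+y_j^2). \tag{E}\label{E}
\end{align}
In the first case $\cT_0=\T^d\times\{0\}$ is a Lagrangian quasi-periodic torus, or QP torus. In the second the origin is an elliptic equilibrium. Without the higher order terms, invariant tori fill the phase space. A basic question of stability theory is how much of this quasi-periodic motion has to survive.

The ergodic hypothesis, applied to weakly coupled oscillators, predicts that almost none does. KAM theory contradicts it under a non-degeneracy condition. Katok \cite{K73} showed that some $C^\infty$ perturbations of degenerate integrable systems are nevertheless ergodic on their energy levels. In the analytic category, Farr\'e and Fayad \cite{FF} constructed QP tori that are unstable, and QP tori near which the invariant tori have measure zero. Their systems always keep the first integral $r_d$ and a hyperplane foliated by invariant tori. They point out that carrying analytic constructions from tori to equilibria is a serious difficulty, as the action-angle variables are singular there.

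We prove that for a Baire generic $\om$, analyticity forces no quasi-periodic motion beyond the obvious one: the torus $\cT_0$ in case \eqref{T}, the origin and the $d$ Lyapunov families of periodic orbits in case \eqref{E}. When the quadratic part in \eqref{E} is definite, our examples are ergodic on every energy level near the origin.

We use the approximation by conjugation (AbC) method \cite{AK}. The examples are obtained from limits of pairs
\[
H_n=\la\om,I+a_n^I\ra,\qquad \Om_n=\sum_{j=1}^d d(\theta_j+a_{n,j}^\theta)\wedge d(I_j+a^I_{n,j}),
\]
where the $a_n$ are smooth, non-holomorphic functions on a complex domain. The $a_n$ diverge, but $H_n$ and $\Om_n$ converge. The limit form defines a new complex structure for which the limit Hamiltonian is holomorphic, and a last change of variables brings this structure back to the standard one.

The idea of cutting off entire conjugacies and absorbing the error in the complex structure is due to Berger \cite{B1,B2}, who introduced it for maps of surfaces. To treat flows in all dimensions we combine it with three ingredients. The cut-off is made in a thin neighborhood of a complex hypersurface such as $\{I_1\cdots I_d=0\}$, and it preserves the energy exactly. A Markov operator on the space of actions produces equidistribution on all energy levels at once. Finally, an $L^2$ estimate for $\bar\partial$ controls the last change of variables on a domain fixed in advance.

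\section{Notations}

\begin{itemize}
\item We write $\T=\R/2\pi\Z$. The real phase space is $M$ and its complexification is $M_\C$. In case \eqref{T} we set $I=r$. In case \eqref{E} the angles are defined by $x_j-iy_j=\sqrt{2I_j}\,e^{i\theta_j}$. At a complex point with $I_j\neq0$, the formula $e^{2i\theta_j}=(x_j-iy_j)/(x_j+iy_j)$ defines $\theta_j$ modulo $\pi$. In both cases the symplectic form is $\Om=\sum d\theta_j\wedge dI_j$, and $\T^d$ acts on $M_\C$ by translation of the angles.

\item Let $\varrho=|\mathrm{Im}\,\theta|^2+|r|^2$ in case \eqref{T} and $\varrho=|x|^2+|y|^2$ in case \eqref{E}. We put $B_R=\{\varrho<R^2\}\subset M_\C$ and $W_R=B_R\cap M$.

\item Complex conjugation on $M_\C$ is denoted by $\sigma$. A function or form $f$ is \emph{real} if $\sigma^*f=\bar f$. We denote by $C^\om_R$ the space of bounded real holomorphic functions on $B_R$, with the supremum norm $\|\cdot\|_R$.

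\item \emph{Strata.} In case \eqref{E}, for a non-empty $S\subset\{1,\dots,d\}$, we set
\[
U_S=(0,\infty)^S,\qquad s_S(I)=\prod_{j\in S}I_j,\qquad M_S^\circ=\{I_j>0\iff j\in S\}\subset M .
\]
In case \eqref{T} we only use $S=\{1,\dots,d\}$, with
\[
U_S=\R^d\setminus\{0\},\qquad s_S(I)=I_1^2+\dots+I_d^2,\qquad M_S^\circ=M\setminus\cT_0 .
\]
Thus $M_S^\circ=\T^S\times U_S$, and $s_S$ is a polynomial that is positive on $U_S$. The closure of $M_S^\circ$ is denoted by $M_S$. We write $\cC_S=(\C/2\pi\Z)^S\times\C^S$ and view $\R^S$ as a subspace of $\R^d$.

\item A vector is non-resonant if its coordinates are rationally independent. Minimal sets are non-empty and compact.
\end{itemize}

\section{A reminder on normal forms and KAM stability}

We say that $H$ has a \emph{linear Birkhoff normal form} (BNF) if a formal symplectic change of variables takes it to $\la\om,I\ra$. In case \eqref{E} the change of variables is tangent to the identity at $0$. In case \eqref{T} it has the form $(\theta+\cO(r),r+\cO(r^2))$, with coefficients analytic in $\theta$. If $\om$ is Diophantine and the BNF is linear, then $H$ is integrable near the torus or the equilibrium, by a theorem of R\"ussmann \cite{Ru,EFK}.

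The torus or equilibrium is \emph{KAM stable} if the Lagrangian QP tori have density one at it. This holds when the BNF is non-degenerate in the sense of R\"ussmann \cite{EFK,EFKpoint}. Herman \cite{He} conjectured that a Diophantine frequency is enough to produce a set of tori of positive measure; for equilibria a proof is proposed in the preprint \cite{GvS}. An analytic Diophantine QP torus is never isolated from other QP tori \cite{EFK}. None of these results is used in our proofs.

\section{Statement of the main results}

For each $d\geq2$ there is a residual set $\cR\subset\R^d$ of non-resonant vectors for which Theorems \ref{A}, \ref{B} and \ref{Cc} hold.

\subsection{Ergodicity}

Analytic versions of the AbC method were developed on odd-dimensional spheres by Fayad and Katok \cite{FK}, and on the cylinder, the disc and the two-sphere by Berger \cite{B1,B2}. These works concern diffeomorphisms, and the symplectic ones concern dimension two. Our first result is an analytic counterpart, for systems of oscillators, of Katok's theorem \cite{K73}.

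\begin{Main}\label{A}
Let $\om\in\cR$ have positive coordinates and let $R,\eps>0$. There exists $H\in C^\om_R$ as in \eqref{E}, strictly convex on $W_R$, with linear BNF and $\|H-\la\om,I\ra\|_R<\eps$, with the following properties. For every $e>0$ such that $\{H\leq e\}$ is a compact subset of $W_R$:
\begin{itemize}
\item[$i)$] The flow is ergodic for the Liouville measure of $\{H=e\}$.
\item[$ii)$] It has exactly $2^d-1$ ergodic invariant probability measures on $\{H=e\}$, namely the Liouville measures of the spheres $\{H=e\}\cap M_S$.
\item[$iii)$] It has exactly $d$ periodic orbits on $\{H=e\}$, and no other minimal set.
\end{itemize}
\end{Main}

The origin is thus Lyapunov stable and formally linearizable, but it has a neighborhood containing no quasi-periodic torus of dimension two or more. By Lyapunov's centre theorem, the $d$ periodic orbits in $iii)$ cannot be removed. Since $\cR$ is dense, the examples accumulate on every positive definite harmonic oscillator.

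\begin{Coro}\label{cor}
For every $d\geq2$ there are strictly convex real analytic hypersurfaces in $\R^{2d}$, arbitrarily close to the round sphere, whose characteristic flow is ergodic and has exactly $d$ closed orbits. There are real analytic (non-reversible) Finsler metrics on $S^2$, arbitrarily close to the round metric, with ergodic geodesic flow and exactly two closed geodesics.
\end{Coro}

\subsection{Isolated quasi-periodic tori}

In the examples of \cite{EFK} (smooth) and \cite{FF} (analytic) in which KAM stability fails, $\cT_0$ lies in a hyperplane foliated by invariant tori. Farr\'e and Fayad \cite[\S4.4]{FF} ask whether a Liouville QP torus can be completely isolated, and note that this is unknown for smooth Hamiltonians too.

\begin{Main}\label{B}
Let $\om\in\cR$ and $R,\eps>0$. There exists $H\in C_R^\om$ as in \eqref{T}, with linear BNF and $\|H-\la\om,r\ra\|_R<\eps$, such that the Haar measure of $\cT_0$ is the only invariant probability measure with compact support in $W_R$.

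Consequently every non-empty compact invariant subset of $W_R$ contains $\cT_0$, and almost every orbit leaves $W_R$.
\end{Main}

In particular $W_R$ contains no other invariant torus of dimension at most $d$, whatever the dynamics on it.

\subsection{Lyapunov stability}

The unstable analytic equilibria of \cite{Fa} have a divergent BNF (see \cite{FF}), and those of \cite{FPSS} use at least five degrees of freedom. It is asked in \cite[\S4.1]{FF} whether a non-integrable analytic Hamiltonian can have a convergent BNF at an elliptic equilibrium. Theorem \ref{A} gives stable examples. The following ones are unstable.

\begin{Main}\label{Cc}
Let $\om\in\cR$ have coordinates of both signs and let $R,\eps>0$. There exists $H\in C^\om_R$ as in \eqref{E}, with linear BNF and $\|H-\la\om,I\ra\|_R<\eps$, such that almost every orbit leaves $W_R$. The only minimal sets in $W_R$ are the origin and the periodic orbits in the $d$ coordinate planes.
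\end{Main}

\subsection{Pseudo-rotations}

Le Roux and Seyfaddini \cite{LS} constructed smooth ergodic pseudo-rotations on all toric symplectic manifolds. For analytic ones on $S^2$ see \cite{B2,De}. We give a toric manifold the analytic structure coming from Delzant's construction \cite{Dz}.

\begin{Main}\label{D}
Every closed toric symplectic manifold has a real analytic Hamiltonian diffeomorphism whose ergodic invariant probability measures are exactly the normalized symplectic volumes of the preimages of the faces of the moment polytope (the polytope itself included). In particular it is ergodic, and its only periodic points are the fixed points of the torus action.
\end{Main}

\begin{remark}
The set $\cR$ is not explicit, and by R\"ussmann's theorem it consists of Liouville vectors. Our Hamiltonians are holomorphic on an arbitrarily large bounded domain. Unlike those of \cite{FF}, they are not claimed to be entire.
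\end{remark}

\section{Constructions}\label{constr}

We treat \eqref{T} and \eqref{E} together. Fix a rational subspace $\fk\subset\R^d$. We take $\fk=0$ in case \eqref{T}; a non-zero $\fk$ is needed only for Theorem \ref{D}. Let $K$ be the closed subgroup of $\T^d$ that is the image of $\fk+\pi\Z^d$. Fix $R>0$ and put $B=\overline{B_{R+2}}$ and $W=B\cap M$.

A smooth, real, $K$-invariant function $a=(a^\theta,a^I):B\to\C^d\times\C^d$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] in case \eqref{E}, each pair $(a_j^\theta,a_j^I)$ vanishes near $\{I_j=0\}\subset B$, and in case \eqref{T}, $a$ vanishes near $\{s_S=0\}\subset B$;
\item[(A2)] $\la\xi,a^I\ra=0$ for all $\xi\in\fk$;
\item[(A3)] the formula $\Phi_a=(\theta+a^\theta,I+a^I)$ defines an embedding $\Phi_a:W\to M$ that sends each $W\cap M_S^\circ$ into $M_S^\circ$.
\end{itemize}
In case \eqref{E} it is understood that $\Phi_a$ leaves $(x_j,y_j)$ unchanged near $\{I_j=0\}$. The function $a=0$ is admissible. We set
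\begin{equation}\label{pair}
H_{a,\om}=\la\om,I+a^I\ra,\qquad \Om_a=\sum_j d(\theta_j+a_j^\theta)\wedge d(I_j+a_j^I).
\end{equation}
By (A1), the one-form $\sum_j(a^\theta_j\,dI_j-a_j^I\,d\theta_j+a_j^\theta\,da_j^I)$ is smooth on $B$. Its differential is $\Om_a-\Om$. Hence $\Om_a$ is a smooth, exact, real, $K$-invariant complex-valued two-form on $B$. If $X_\xi$ generates the action of $\xi\in\fk$, then \eqref{pair} gives
\begin{equation}\label{closed}
\Om_a^{d+1}=0,\qquad dH_{a,\om}\wedge\Om_a^d=0,\qquad \iota_{X_\xi}\Om_a=d\la\xi,I\ra .
\end{equation}
On $W$ we have $\Om_a=\Phi_a^*\Om$. So $\Phi_a$ conjugates the Hamiltonian flow of the pair $(H_{a,\om},\Om_a)$ to the linear flow of frequency $\om$.

From now on we only consider the sets $S$ with $\R^S\cap\fk^\perp\neq0$, which is no restriction if $\fk=0$. For each of them fix a non-zero $v_S\in\R^S\cap\fk^\perp$. Every $K$-invariant function $f$ on a real ball satisfies
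\begin{equation}\label{polar}
|\partial_{I_j}f|\leq C\|f\|_{C^2}.
\end{equation}
Indeed, in case \eqref{E} we have $\partial_{I_j}f=(x_j\partial_{x_j}f+y_j\partial_{y_j}f)/2I_j$, and $f$ is even in $(x_j,y_j)$.

Suppose that $\la\om,v_S\ra\neq0$ and that $H$ is $K$-invariant and $C^2$-close to $\la\om,I\ra$. Then $\la v_S,\partial_IH\ra\neq0$ by \eqref{polar}. The joint level sets in $M_S^\circ$ of $H$ and of the functions $\la\xi,I\ra$, $\xi\in\fk$, are therefore the fibres of a submersion. We call them \emph{leaves}; they need not be connected. The symplectic volume of $M_S^\circ$ induces on each leaf a Liouville measure, defined up to a factor. Theorems \ref{A}--\ref{D} will be deduced from the following statement.

\begin{theorem}\label{th1}
Let $R,\eps>0$. For a residual set of $\om\in\R^d$ there exists a $K$-invariant $H\in C^\om_R$, of the form \eqref{T} or \eqref{E} respectively, with linear BNF and $\|H-\la\om,I\ra\|_R<\eps$, whose leaves are well defined and have the following property. If an invariant probability measure has compact support in $W_R$ and gives full mass to a leaf, then it has a locally constant density with respect to the Liouville measure of that leaf.
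\end{theorem}

\section{Proofs}

Let $\Lambda$ be a subgroup of $2\Z^S$. A function of $(\theta_j,I_j)_{j\in S}$ has \emph{spectrum in} $\Lambda$ if all its Fourier modes lie in $\Lambda$. The flow of such a Hamiltonian moves the actions parallel to the span of $\Lambda$. It commutes with every translation $\tau\in\T^S$ such that $\la k,\tau\ra\in2\pi\Z$ for all $k\in\Lambda$, in particular with translations by $\pi\Z^S$.

Let $\cG(S,\Lambda)$ be the group generated by the time-one maps of smooth Hamiltonians with compact support in $\T^S\times U_S$ and spectrum in $\Lambda$. It acts on $M$, leaving the other variables unchanged. If $h$ is a composition of flows, $h-\id$ denotes the total displacement along these flows. This is a single-valued function with values in $\C^S\times\C^S$.

\subsection{Mixing the actions}

For a function $F$ on $\T^S\times U_S$, let $[F](c)$ be its mean value on $\T^S\times\{c\}$.

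\begin{proposition}\label{mix}
Let $V$ be the real span of $\Lambda$. Let $F$ be continuous with compact support in $\T^S\times U_S$, and suppose that $[F]=\dv\zeta$ for a compactly supported $C^1$ map $\zeta:U_S\to V$. Then
\[
\inf_{g\in\cG(S,\Lambda)}\ \sup_{U_S}\big|[F\circ g]\big|=0 .
\]
\end{proposition}

\begin{proof}
We may assume $V\neq0$. For $g\in\cG(S,\Lambda)$ and a function $f$ on $U_S$, put $P_gf=[f\circ I\circ g]$. This operator does not increase the supremum norm.

\emph{Products of the operators $P_g$.} Replace each Hamiltonian $G$ used to define $g$ by $G(N\theta,I)/N$. This gives $g^{(N)}\in\cG(S,\Lambda)$ with
\[
g^{(N)}(\theta,c)=\big(\theta+\cO(1/N),\ I\circ g(N\theta,c)\big).
\]
Since $(\theta,N\theta)$ equidistributes in $\T^S\times\T^S$, we have $[F'\circ g^{(N)}]\to P_g[F']$ uniformly, for every continuous compactly supported $F'$. By induction, any $P_{g_m}\cdots P_{g_1}[F]$ is a uniform limit of functions $[F\circ g]$. So it suffices to make such a product small.

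\emph{Convolutions.} Let $k_1,\dots,k_p\in\Lambda$ be a basis of $V$. Given a compact set $Q\subset U_S$, take $b\in C_c^\infty(U_S)$ equal to $1$ near $Q$. Let $g_Q$ be the time-one map of $\delta\,b(I)\sum_i\sin\la k_i,\theta\ra$. For small $\delta$ and for $c$ in a fixed neighborhood $Q'$ of $Q$,
\begin{equation}\label{shift}
I\circ g_Q(\theta,c)=c-X(\theta),\qquad X(\theta)=\delta\sum_ik_i\cos\la k_i,\theta\ra .
\end{equation}
For $c\notin Q'$, neither $I\circ g_Q(\theta,c)$ nor $c-X(\theta)$ lies in $Q$. The angles $\la k_i,\theta\ra$ are independent and uniformly distributed. Hence the law of $X$ has a density $\nu_Q\in L^1(V)$ that is positive near $0$. For $f$ supported in $Q$, the function $P_{g_Q}f$ is the convolution $\nu_Q*f$ along $V$.

\emph{Decay in $L^2$.} Let $f=[F]$, $Q=\supp\zeta$ and $g=g_Q$. Consider a slice $\Pi=(c_0+V)\cap U_S$. The map $g$ preserves $\T^S\times\Pi$ and its Lebesgue measure. So $P_g$ is a contraction of $L^2(\Pi)$ with adjoint $P_{g^{-1}}$. Put $P=P_{g^{-1}}P_g$. By the spectral theorem, $P^mf$ converges in $L^2(\Pi)$ to the orthogonal projection of $f$ on the space of fixed vectors of $P$.

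If $Pu=u$, then $\|P_gu\|=\|u\|=\|u\circ I\circ g\|$, so $u\circ I\circ g$ is almost everywhere independent of $\theta$. By \eqref{shift}, $u$ is then locally constant on a neighborhood of $Q\cap\Pi$ in $\Pi$. It follows that $u$ is orthogonal to $f=\dv\zeta$. Thus $\|P^mf\|_{L^2(\Pi)}$ decreases to $0$.

\emph{Uniform decay.} The functions $P^mf$ are continuous, uniformly bounded, and supported in one compact set $Q_1\subset U_S$. Their $L^2$ norms depend continuously on the slice, so by Dini's theorem they tend to $0$ uniformly over all slices. Approximating $\nu_{Q_1}$ in $L^1$ by functions in $L^2$, we conclude that $P_{g_{Q_1}}P^mf=\nu_{Q_1}*P^mf\to0$ uniformly.
\end{proof}

\subsection{Entire conjugacies}

The next statement plays the role of the approximation theorem of \cite{B1}. Its proof ends with an argument of Anders\'en--Lempert type \cite{AL}.

\begin{proposition}\label{entire}
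For every $g\in\cG(S,\Lambda)$ there is $\kappa>0$ such that $g=\id$ where $s_S\leq\kappa$ and the following holds. Let $L\subset\{|s_S|<\kappa\}\subset\cC_S$ and $L'\subset\T^S\times\R^S$ be compact, and let $\eta>0$. There is a finite composition $h$ of complete flows of real entire Hamiltonians on $\cC_S$ with spectrum in $\Lambda$, such that
\[
|h-\id|<\eta\ \text{ on }L,\qquad |h-g|<\eta\ \text{ on }L' .
\]
\end{proposition}

\begin{proof}
Write $s=s_S$. The property passes to compositions, by enlarging $L$ and $L'$. So we may assume that $g$ is the time-one map of a single Hamiltonian $G$. Choose $\kappa$ with $s>3\kappa$ on $\supp G$. Let $L_1\subset\{|s|<\kappa\}$ be a compact neighborhood of $L$. Let $L_1'$ be the product of $\T^S$ with a closed ball, containing $L'\cup\supp G$ in its interior.

Take a smooth $b_0:\R\to\R$ equal to $0$ on $(-\infty,2\kappa]$ and to $1$ on $[3\kappa,\infty)$. Then $b_0(s)G=G$. Choose a real trigonometric polynomial $G_1$, with spectrum in $\Lambda$ and coefficients polynomial in $I$, so close to $G$ in $C^1(L_1')$ that $b_0(s)G_1$ is also close to $G$ in $C^1(L_1')$.

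Let $A>\sup_{L_1'}|s|$. The set $\{|z|\leq\kappa\}\cup[-A,A]$ has connected complement in $\C$. By Mergelyan's theorem, the function equal to $b_0'$ on the segment and to $0$ on the disc is a uniform limit of polynomials on this set. By symmetry they can be taken real. Integrating them from $0$, we find real polynomials $b$ that tend to $b_0$ in $C^1([-A,A])$ and to $0$ in $C^1$ on the disc. We choose $b$ after $G_1$, so that the vector field of $G_2=b(s)G_1$ is as close as we wish to that of $G$ on $L_1'$, and to $0$ on $L_1$. By Gronwall's inequality, the flow of $G_2$ exists on $L\cup L'$ up to time one, and its time-one map satisfies the two estimates.

It remains to replace this flow by complete ones. The function $G_2$ is the sum of a real polynomial in $I$ and finitely many terms $q(I)\cos(\la k,\theta\ra+\phi)$, with $k\in\Lambda\setminus\{0\}$, $\phi\in\R$ and $q$ a real polynomial. Write $q=\la k,\nabla f\ra$ with $f$ a real polynomial. The corresponding term is the locally uniform limit on $\cC_S$, as $\delta\to0$, of
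\[
\delta^{-1}f\big(I+\delta k\cos(\la k,\theta\ra+\phi)\big)-\delta^{-1}f(I).
\]
A polynomial in $I$ has a complete flow. So does its composition with the symplectic automorphism $(\theta,I)\mapsto(\theta,I+\delta k\cos(\la k,\theta\ra+\phi))$. Hence $G_2$ is a locally uniform limit of finite sums of real entire Hamiltonians with spectrum in $\Lambda$ and complete flows $\varphi_1^t,\dots,\varphi_m^t$. For a sum close enough to $G_2$, the flow exists on $L\cup L'$ up to time one and still satisfies the two estimates. By the Lie--Trotter formula, $h=(\varphi_1^{1/N}\circ\dots\circ\varphi_m^{1/N})^N$ converges uniformly on $L\cup L'$ to the time-one map of the sum.
\end{proof}

\subsection{Cutting off}

\begin{proposition}\label{cut}
Let $a$ be admissible, let $\Lambda\subset2\Z^S$ be orthogonal to $\fk$, and let $g\in\cG(S,\Lambda)$. For every integer $l\geq1$ and every $\eta>0$ there is an admissible $a'$ such that:
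\begin{itemize}
\item[$i)$] $H_{a',\om}=H_{a,\om}$ on $B$, for all $\om$ orthogonal to $\Lambda$;
\item[$ii)$] $\|\Om_{a'}-\Om_a\|_{C^l(B)}<\eta$;
\item[$iii)$] $\mathrm{dist}(\Phi_{a'},g\circ\Phi_a)<\eta$ on $W$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $s=s_S(I)$, a function on $B$, and take $\kappa$ from Proposition \ref{entire}. By (A1), $s_S(I+a^I)$ vanishes on $\{s=0\}$. By compactness there is $\rho>0$ such that $|s_S(I+a^I)|<\kappa$ on $\{|s|\leq4\rho\}$. In particular $g\circ\Phi_a=\Phi_a$ at the real points of this set.

On $\{s\neq0\}$ consider the map $A=(\theta_j+a_j^\theta,I_j+a_j^I)_{j\in S}$, with values in $\cC_S$ modulo translations by $\pi\Z^S$. The set of all values of $A$ on $\{\rho\leq|s|\leq4\rho\}$ is a compact subset of $\{|s_S|<\kappa\}$. Let $L$ be a compact neighborhood of it in $\{|s_S|<\kappa\}$. Let $L'$ be the set of all values of $A$ on $W\cap\{|s|\geq\rho\}$, a compact subset of $\T^S\times U_S$.

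Let $h$ be given by Proposition \ref{entire} with an accuracy $\eta'$ to be chosen. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\begin{equation}\label{step}
a'=a+\chi(|s|/\rho)\,(h-\id)\circ A ,
\end{equation}
the components with $j\notin S$ being unchanged. The increment is single-valued and $K$-invariant, because $\Lambda\subset2\Z^S\cap\fk^\perp$. It is smooth and real, and it vanishes on $\{|s|\leq\rho\}$. Its action part lies in the complex span of $\Lambda$. This gives (A1), (A2) and $i)$.

On $\{|s|\leq\rho\}$ we have $a'=a$. On $\{|s|\geq2\rho\}$ the map $A$ is replaced by $h\circ A$. Since $h$ is symplectic on all of $\cC_S$, we have $\Om_{a'}=\Om_a$ there, however large $a'$ is. On $\{|s|\leq4\rho\}$, Cauchy's estimates on $L$ show that $a'-a\to0$ in $C^{l+1}$ as $\eta'\to0$. This gives $ii)$.

On $W\cap\{|s|\geq\rho\}$, the $S$-coordinates of $\Phi_{a'}$ tend uniformly to those of $g\circ\Phi_a$ as $\eta'\to0$. The latter stay in a compact subset of $\T^S\times U_S$. So for small $\eta'$ the map $\Phi_{a'}$ is well defined, preserves the strata, and satisfies $iii)$.

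Finally, $\Phi_{a'}$ is an injective immersion on $W\cap\{|s|\geq2\rho\}$, where it equals $h\circ\Phi_a$. It is also one on $W\cap\{|s|\leq3\rho\}$, where it is the restriction of a $C^1$-small perturbation of the embedding $\Phi_a$. The compact sets $W\cap\{|s|\leq2\rho\}$ and $W\cap\{|s|\geq3\rho\}$ have disjoint images under $g\circ\Phi_a$, hence under $\Phi_{a'}$. This proves (A3).
\end{proof}

\subsection{Equidistribution at finite scales}\label{finite}

Let $O\subset\R^d$ be an open ball on whose closure no $\la\om,v_S\ra$ vanishes. Let $\cU$ be the set of pairs $(H,\Om')$, formed of a $K$-invariant smooth real-valued function and closed two-form on $W$, such that
\[
\|H-\la\om,I\ra\|_{C^2}+\|\Om'-\Om\|_{C^2}<3\eta_1\quad\text{for some }\om\in O .
\]
We give $\cU$ the $C^2$ distance. The constant $\eta_1$ is taken so small that the leaves are well defined and that $\Om'$ is symplectic on every $W\cap M_S$. The Hamiltonian vector field of a pair in $\cU$ is tangent to each $M_S$, since $M_S$ is the fixed set of a subgroup of $K$.

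For each $S$ choose a countable family of smooth vector fields with compact support in $W_{R+2}\cap M_S^\circ$. We require every such field to be a $C^1$ limit of members of the family supported in a common compact set. Enumerate all of them as $(S_n,Y_n)_{n\geq1}$, each appearing infinitely often.

Given a pair in $\cU$, project $Y_n$ orthogonally on the tangent spaces of the leaves. Let $D_n$ be the divergence of the projected field with respect to the volume defined by $\Om'$ on $M^\circ_{S_n}$. This is a function on $W\cap M_{S_n}$, supported in $\supp Y_n$. It depends continuously on the pair, in the supremum norm. Consider the following condition.

\begin{description}
\item[$(\cP_n)$] There is $T>0$ such that every orbit segment $\gamma:[0,T]\to W\cap M_{S_n}$ satisfies $\big|\frac1T\int_0^TD_n(\gamma(t))\,dt\big|<\frac1n$.
\end{description}

This condition is open in $\cU$. Indeed, fix $T$, and suppose that a convergent sequence of pairs has orbit segments violating the inequality. By the Arzel\`a--Ascoli theorem a subsequence of these segments converges to a violating segment of the limit pair.

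\begin{proposition}\label{equi}
Let $a$ be admissible and let $\bar\om\in O\cap\Q^d$ be such that $(H_{a,\bar\om},\Om_a)\in\cU$. For all $n$, $l$ and $\eta>0$ there is an admissible $a'$ with
\[
H_{a',\bar\om}=H_{a,\bar\om},\qquad \|\Om_{a'}-\Om_a\|_{C^l(B)}<\eta,
\]
such that $(H_{a',\om},\Om_{a'})$ lies in $\cU$ and satisfies $(\cP_n)$ for every non-resonant $\om$ close enough to $\bar\om$.
\end{proposition}

\begin{proof}
Let $S=S_n$, $V=\R^S\cap(\fk+\R\bar\om)^\perp$ and $\Lambda=V\cap2\Z^S$. The subspace $V$ is rational, so $\Lambda$ spans it. Let $D$ be the function $D_n$ of the pair $(H_{a,\bar\om},\Om_a)$. Let $F=D\circ\Phi_a^{-1}$, extended by zero to $\T^S\times U_S$.

The map $\Phi_a$ takes the volume of $\Om_a$ to the standard volume, and it takes the leaves into the sets $\T^S\times(c+V)$. So $F$ is the standard divergence of a compactly supported vector field whose action component lies in $V$. Averaging over the angles shows that $F$ satisfies the hypothesis of Proposition \ref{mix}. Choose $g\in\cG(S,\Lambda)$ with $\sup|[F\circ g^{-1}]|<1/(2n)$, and apply Proposition \ref{cut} to obtain $a'$.

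Let $D'$ be the function $D_n$ of $(H_{a',\om},\Om_{a'})$, and let $F'=D'\circ\Phi_{a'}^{-1}$, extended by zero. We claim that $\sup|F'-F\circ g^{-1}|<1/(2n)$, provided that Proposition \ref{cut} is applied with enough accuracy and that $\om$ is then close enough to $\bar\om$. At a point $p=\Phi_{a'}(z)$, the value $F'(p)=D'(z)$ is close to $D(z)=F\circ g^{-1}(g\circ\Phi_a(z))$. By uniform continuity this is close to $F\circ g^{-1}(p)$. At the other points both functions vanish. Indeed, on $W\cap M_S$ the map $\Phi_{a'}$ is uniformly close to the embedding $g\circ\Phi_a$, so by Brouwer's theorem its image contains the compact set $g\circ\Phi_a(\supp Y_n)$.

Thus $\sup|[F']|<1/n$. If $\om$ is non-resonant, the time averages of $F'$ along the linear flow converge uniformly to $[F']$, as one sees by approximating $F'$ by trigonometric polynomials. Since $\Phi_{a'}$ maps orbit segments to orbit segments of the linear flow, $(\cP_n)$ follows.
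\end{proof}

\subsection{Convergence}

\begin{proposition}\label{conv}
Let $l\geq2$ and $\eta>0$. For a residual set of $\om\in\R^d$ there are admissible functions $a_n$ such that $(H_{a_n,\om},\Om_{a_n})$ converges in $C^\infty(B)$ to a pair $(H_\infty,\Om_\infty)$ with
\[
\|H_\infty-\la\om,I\ra\|_{C^l(B)}+\|\Om_\infty-\Om\|_{C^l(B)}<\eta .
\]
The leaves of this pair are well defined, and its flow on $W_{R+2}$ has the property of invariant measures stated in Theorem \ref{th1}.
\end{proposition}

\begin{proof}
We use the Banach--Mazur game. Two players alternately choose non-empty open sets $O_1\supset O_1'\supset O_2\supset O'_2\supset\cdots$ in $\R^d$. A set is residual if the second player can force the intersection to lie in it \cite[Theorem 8.33]{Ke}.

Shrinking $O_1$, we may assume that it is a ball $O$ as in Section \ref{finite}. We fix the corresponding $\eta_1<\eta/3$ and put $a_0=0$. At round $n$ we are given $O_n$, $a_{n-1}$ and $\eta_n$. Choose $\om_n\in O_n\cap\Q^d$. Proposition \ref{equi} gives $a_n$ with
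\[
\|\Om_{a_n}-\Om_{a_{n-1}}\|_{C^{l+n}(B)}<\eta_n/2,\qquad
H_{a_n,\om}-H_{a_{n-1},\om}=\la\om-\om_n,\,a_n^I-a_{n-1}^I\ra .
\]
Choose a non-resonant $\om_n^*\in O_n$ so close to $\om_n$ that, for $\om=\om_n^*$, the last function has $C^{l+n}(B)$ norm less than $\eta_n/2$, and $(H_{a_n,\om},\Om_{a_n})$ satisfies $(\cP_n)$. Since $(\cP_n)$ is open, there are a ball $O_n'\subset O_n$ around $\om_n^*$ and $0<\eta_{n+1}\leq\eta_n/2$ such that, for all $\om\in O_n'$:
\begin{itemize}
\item $\|H_{a_n,\om}-H_{a_{n-1},\om}\|_{C^{l+n}(B)}<\eta_n/2$;
\item every pair of $\cU$ within distance $2\eta_{n+1}$ of $(H_{a_n,\om},\Om_{a_n})$ satisfies $(\cP_n)$.
\end{itemize}
As $\sum\eta_n\leq2\eta_1$, the pairs remain in $\cU$ and the game can continue. For $\om\in\bigcap O_n'$ they converge in $C^\infty(B)$. The limit satisfies the required estimate and every $(\cP_n)$.

Let $\mu$ be an invariant probability measure of the limit flow, with compact support in $W_{R+2}$ and carried by a leaf in $M_S^\circ$. If $S_n=S$, integrating the inequality of $(\cP_n)$ gives $|\int D_n\,d\mu|\leq1/n$. Each field appears infinitely often, so $\int D_n\,d\mu=0$. By density, $\int\dv Y\,d\mu=0$ for every field $Y$ tangent to the leaves and compactly supported in $W_{R+2}\cap M_S^\circ$.

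Take local coordinates in which the volume is standard and the leaves are parallel affine subspaces. The last identity says that all derivatives of $\mu$ along its leaf vanish in the sense of distributions. So $\mu$ has a locally constant density on the leaf.
\end{proof}

\subsection{Recovering analyticity}

We use H\"ormander's estimate in the following form \cite[Chapter VIII, Theorem 6.1]{Dm}. Let $X$ be a Stein manifold of dimension $N$, let $\varrho$ be smooth and strictly plurisubharmonic, and give $X$ the K\"ahler form $i\partial\bar\partial\varrho$. If $\beta$ is a $\bar\partial$-closed $(N,1)$-form with $\int|\beta|^2e^{-\varrho}<\infty$, then $\beta=\bar\partial u$ for an $(N,0)$-form $u$ with $\int|u|^2e^{-\varrho}\leq\int|\beta|^2e^{-\varrho}$.

\begin{proposition}\label{straight}
There is an integer $l\geq 2$ such that for every $\delta>0$ there is $\eta>0$ with the following property. Let $\Om'$ be a smooth, exact, real, $K$-invariant complex-valued two-form on $B$, with $(\Om')^{d+1}=0$ and $\|\Om'-\Om\|_{C^l(B)}<\eta$. Then there is a smooth embedding $\Theta:B_{R+1}\to B_{R+2}$, commuting with $\sigma$ and $K$, such that $\Theta^*\Om'=\Om$ and $\|\Theta-\id\|_{C^1}<\delta$.
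\end{proposition}

\begin{proof}
For small $\eta$ we have $(\Om')^d\wedge(\overline{\Om'})^d\neq0$. So the kernel $E$ of $\Om'$ in the complexified tangent bundle has rank $2d$, and $E\cap\bar E=0$. It is involutive because $\Om'$ is closed. By the Newlander--Nirenberg theorem \cite{NN}, $E$ is the bundle $T^{0,1}$ of a complex structure $J'$ on $B_{R+2}$. For this structure $\Om'$ is a holomorphic symplectic form, $K$ acts holomorphically, and $\sigma$ is antiholomorphic.

The structure $J'$ is $\cO(\eta)$-close in $C^l$ to the standard one. Hence $\varrho$ is strictly plurisubharmonic for $J'$, and the associated metric is uniformly comparable to the Euclidean metric. The exhaustion $-\log((R+2)^2-\varrho)$ shows that $(B_{R+2},J')$ is Stein.

Let $z$ be one of the $2d$ standard coordinates of $M_\C$. The form $\bar\partial_{J'}z$ is single-valued, even if $z$ is an angle, and is $\cO(\eta)$ in $C^l$. Apply H\"ormander's estimate to $\bar\partial_{J'}z\wedge(\Om')^d$. Since $(\Om')^d$ is a holomorphic volume form, we get a function $v_z$ with $\bar\partial_{J'}v_z=\bar\partial_{J'}z$ and $\|v_z\|_{L^2}=\cO(\eta)$. For $l$ large, interior elliptic estimates show that $v_z$ is smooth and is $\cO(\eta)$ in $C^2$ on compact subsets.

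The map $\Psi$ with components $z-v_z$ is therefore holomorphic from $J'$ to the standard structure, and is close to the identity. The compact group generated by $K$ and $\sigma$ acts by affine isometries. Averaging the maps $\gamma^{-1}\circ\Psi\circ\gamma$ over this group, we may assume that $\Psi$ commutes with it. For small $\eta$, $\Psi$ has an inverse close to the identity on $B_{R+7/4}$. There $\alpha=(\Psi^{-1})^*\Om'-\Om$ is an exact, real, $K$-invariant holomorphic two-form of size $\cO(\eta)$.

On $B_{R+3/2}$ we can write $\alpha=d\beta$, with $\beta$ holomorphic of size $\cO(\eta)$. In case \eqref{E}, use the radial homotopy. In case \eqref{T}, contract $r$ to $0$, and then average over the real translations of $\theta$. The homotopy formulas give $\alpha=d\beta+\sum c_{ij}\,d\theta_i\wedge d\theta_j$ with constant $c_{ij}$, and the last sum vanishes since $\alpha$ is exact. By averaging we make $\beta$ real and $K$-invariant.

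We conclude with Moser's argument. The holomorphic fields $Y_t$ defined by $\iota_{Y_t}(\Om+t\alpha)=-\beta$ have size $\cO(\eta)$. Their time-one map $m$ is defined on $B_{R+1}$, commutes with $\sigma$ and $K$, and satisfies $m^*(\Om+\alpha)=\Om$. Take $\Theta=\Psi^{-1}\circ m$.
\end{proof}

\subsection{Concluding the proofs}

\begin{proof}[Proof of Theorem \ref{th1}]
It suffices to treat $\om$ in a fixed bounded set. Fix a small $\delta$, take $l$ and $\eta\leq\delta$ from Proposition \ref{straight}, and take $(H_\infty,\Om_\infty)$ from Proposition \ref{conv}. Reality, $K$-invariance, exactness and the identities \eqref{closed} pass to the limit. Proposition \ref{straight} gives $\Theta$ with $\Theta^*\Om_\infty=\Om$. By (A1), $H_\infty-\la\om,I\ra$ and $\Om_\infty-\Om$ vanish to infinite order at the origin in case \eqref{E}, and along $\{r=0\}\subset B$ in case \eqref{T}.

We first normalize $\Theta$. In case \eqref{E} it fixes $0$, since it commutes with $-\id\in K$. The linear map $D\Theta(0)$ preserves $\Om$, and we replace $\Theta$ by $\Theta\circ D\Theta(0)^{-1}$. In case \eqref{T} the two complex structures agree along $\{r=0\}$. So $\Theta^{-1}(\theta,0)=(u(\theta),v(\theta))$ is a real holomorphic Lagrangian embedding close to the inclusion. We compose $\Theta$ on the right with the symplectic map
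\[
(\theta,r)\mapsto\big(u(\theta),\ v(\theta)+{}^t\!Du(\theta)^{-1}r\big),
\]
after which $\Theta$ fixes $\{r=0\}$ pointwise. In both cases the new $\Theta$ is defined on $B_R$, is $\cO(\delta)$-close to the identity, and commutes with $\sigma$ and $K$.

Put $H=H_\infty\circ\Theta$. By \eqref{closed} we have $dH\wedge\Om^d=0$, which means that $H$ is holomorphic. It is real and $K$-invariant, and $\|H-\la\om,I\ra\|_R<\eps$ for small $\delta$.

The Taylor series of $\Theta$ at the origin, or along $\cT_0$, is formally symplectic. In case \eqref{E} it is tangent to the identity. In case \eqref{T} it fixes $\cT_0$ pointwise, so it has the form $(\theta+\cO(r),r+\cO(r^2))$. Its coefficients are analytic, because $\bar\partial\Theta$ vanishes to infinite order along $\{r=0\}$. As $H$ and $\la\om,I\ra\circ\Theta$ have the same Taylor series, $H$ has the form \eqref{T} or \eqref{E} and its BNF is linear.

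Finally, $\Theta$ conjugates the real flows. It preserves the strata, by equivariance in case \eqref{E} and by the normalization in case \eqref{T}. For $\xi\in\fk$, the function $\la\xi,I\ra\circ\Theta-\la\xi,I\ra$ is constant by the third identity in \eqref{closed}, and it vanishes at the origin. So $\Theta$ maps the leaves of $H$ onto open subsets of leaves of $H_\infty$, and respects their Liouville measures. The property of invariant measures now follows from Proposition \ref{conv}.
\end{proof}

We define $\cR$ as the set of non-resonant vectors that belong to the residual sets of Theorem \ref{th1} for both cases, all $\fk$, and all integer values of $R$ and $1/\eps$. Below we apply Theorem \ref{th1} with a radius at least $R+2$ and with a very small $\eps$. By Cauchy's estimates, $H$ is then as close as we wish to $\la\om,I\ra$ in $C^2(W_{R+1})$. By \eqref{polar}, each $\partial_{I_j}H$ is close to $\om_j$. Except for Theorem \ref{D} we take $\fk=0$. The strata are invariant, so an ergodic measure is then carried by a leaf, by the origin, or by $\cT_0$.

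\begin{proof}[Proof of Theorem \ref{B}]
Suppose that an invariant probability measure with compact support in $W_{R+1}$ is carried by a leaf. Write $r=r'+t\om$ with $r'\perp\om$. Starting from any point of the leaf, keep $\theta$ fixed and move $r'$ outwards along a ray through $0$, adjusting $t$ so that $H$ stays constant. This is possible since $\la\om,\partial_rH\ra$ is bounded below by a positive constant. The resulting path lies in the leaf and leaves every compact subset of $W_{R+1}$. The density is constant along it, so the density vanishes identically, which is absurd.

By ergodic decomposition, every invariant probability measure with compact support in $W_{R+1}$ is carried by $\cT_0$, and is thus its Haar measure. Every non-empty compact invariant set supports such a measure, so it contains $\cT_0$.

Let $Q$ be the compact set of points whose forward orbit stays in $\overline{W_R}$. The forward images of $Q$ decrease and have the same volume as $Q$. Their intersection is a compact invariant set with that volume. The Lebesgue measure restricted to it is invariant and gives no mass to $\cT_0$, so it is zero.
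\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{Cc}]
Let $\mu$ be an invariant probability measure with compact support in $W_{R+1}$, carried by a leaf $\{H=e\}\cap M_S^\circ$.

Suppose that the $\om_j$, $j\in S$, have both signs. Choose $v\in(0,\infty)^S$ with $\la\om,v\ra=0$. From any point of the leaf we can move inside the leaf, with $\theta$ fixed and $\dot I$ close to $v$, until we leave every compact subset of $W_{R+1}$. As in the previous proof, this is a contradiction.

So the $\om_j$, $j\in S$, have the same sign. Then $H$ is strictly monotone along the rays of $M_S$. The leaf is a radial graph over an open subset of $M_S^\circ\cap\{\varrho=1\}$. This last set is connected, being the product of a torus and an open simplex. The set where the density of $\mu$ is positive is open and closed in the leaf, and is relatively compact in $W_{R+1}\setminus\{0\}$. Its radial projection is therefore open and closed, hence is everything. Thus the leaf is connected, and $\mu$ is the normalized Liouville measure of the sphere $\{H=e\}\cap M_S$.

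This measure is ergodic, since it is the only invariant probability measure on its leaf. Its support contains the periodic orbits $\{H=e\}\cap M_{\{j\}}$, $j\in S$. A minimal set is the support of an ergodic measure, so it is the origin or one of these orbits. This proves Theorem \ref{A} and the last assertion of Theorem \ref{Cc}.

If $\om$ has coordinates of both signs, we have shown that no compactly supported invariant measure charges the open stratum. The last paragraph of the proof of Theorem \ref{B} then shows that almost every orbit leaves $W_R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For the first assertion, take an energy level in Theorem \ref{A}, with $\om$ close to $(1,\dots,1)$. For $d=2$ this level is invariant under $-\id\in K$. The classical double cover $\R^4\setminus\{0\}\to T^*S^2\setminus S^2$ is analytic and symplectic, has deck transformation $-\id$, and maps round spheres to round cosphere bundles (see \cite{HP}). The image of our level is analytic and $C^2$-close to a round cosphere bundle, so it is fibrewise strictly convex. It is thus the unit cotangent bundle of a Finsler metric. The geodesic flow of this metric is a time change of the quotient of our flow by $-\id$. Each of the two periodic orbits is invariant under $-\id$, so they give two distinct closed geodesics.
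\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Delzant's theorem \cite{Dz}, the manifold is a symplectic quotient $N=Z/K_0$. Here $K_0\subset\T^n$ is a subtorus, with Lie algebra $\fk_0$, acting freely on a compact level set $Z=\{I\in I^*+\fk_0^\perp\}\subset\R^{2n}$. The non-empty intersections $Z_S$ of $Z$ with the strata of $\R^{2n}$ are connected. The sets $Z_S/K_0$ are the preimages of the open faces of the polytope.

We apply Theorem \ref{th1} in case \eqref{E}, with $d=n+1$, $\fk=\fk_0\times\{0\}$, and $\om\in\cR$ such that $\om_d>0$. Every set $S\cup\{d\}$ satisfies the restriction made in Section \ref{constr}. Fix $e$ so large that $I_d\geq1$ on the compact set $\{\la\om,I\ra=e\}\cap(Z\times\R^2)$. Choose $R$ so that this set lies in $W_R$.

For small $\eps$, the invariant set $\Sigma=\{H=e\}\cap(Z\times\R^2)\cap W_R$ is the graph $I_d=u(z,\theta_d)$ of an analytic $K_0$-invariant function on $Z\times\T$, and $\dot\theta_d>0$ on it. Taking $\theta_d$ as time, the flow induced on $\Sigma/K_0=N\times\T$ is generated by the time-periodic Hamiltonian $-u$. Let $f$ be its time-$2\pi$ map. It is an analytic Hamiltonian diffeomorphism of $N$. It preserves each $Z_S/K_0$, and hence also the symplectic volume of $Z_S/K_0$.

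An $f$-invariant probability measure on $Z_S/K_0$ can be suspended, and then lifted with the Haar measure of $K_0$. This gives an invariant measure carried by the leaf $\Sigma\cap M^\circ_{S\cup\{d\}}\simeq Z_S\times\T$, from which the original measure can be recovered. The leaf is connected, so by Theorem \ref{th1} it carries only one invariant probability measure. Therefore the normalized volume is the only $f$-invariant probability measure on $Z_S/K_0$. Since these sets form a finite invariant partition of $N$, the theorem follows.
\end{proof}

\end{document}
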